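\documentclass[11pt, a4paper]{article}

\usepackage[margin=1truein]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\kmax}{k_{\mathrm{max}}}
\newcommand{\Chk}{\textnormal{\textsc{Check}}}
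\newcommand{\Lrn}{\textnormal{\textsc{Learn}}}
\DeclareMathOperator{\Ord}{O}

\title{Weighted Matroid Intersection under Common Independence Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study matroid intersection when the only available operation is to ask whether a set is independent in both matroids.
Bérczi, Király, Yamaguchi, and Yokoi (2023) left open whether even the unweighted problem is tractable in this model.
Oki (2026) recently solved the weighted problem with the strictly stronger minimum rank oracle.

We give a deterministic strongly polynomial-time algorithm for weighted matroid intersection that uses the common independence oracle alone.
It keeps a polynomial-size record of facts about the two hidden exchangeability graphs and solves a linear program built from this record.
Whenever the program fails to settle the question at hand, a new fact can be extracted with the help of smaller minors.
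For the minimum rank oracle, we also reduce the number of calls from $\Ord(k^3n^2)$ to $\Ord(k^2n)$, where $n$ is the size of the ground set and $k$ is the largest size of a common independent set.
\end{abstract}

\section{Introduction}\label{sec:intro}

Weighted matroid intersection asks for a heaviest set that is independent in each of two matroids on the same ground set.
It contains weighted bipartite matching and optimum branchings as special cases, and it is solvable in strongly polynomial time by the classical algorithms of Edmonds~\cite{Edm79}, Lawler~\cite{Law75}, and Frank~\cite{Fra81}.
These algorithms query the two matroids one at a time.
From the answers they build two exchangeability graphs, and they improve the current solution along a path whose arcs come alternately from the two graphs.

The optimization problem, however, depends only on the family of common independent sets, and many pairs of matroids define the same family.
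Bérczi, Király, Yamaguchi, and Yokoi~\cite{BKYY23} asked whether separate access to the matroids is necessary.
The most basic of their models is the \emph{common independence oracle}, which is just the membership test for this family.
They also considered oracles that return the sum, the minimum, or the maximum of the two ranks of a set.
The rank sum and minimum rank oracles are strictly stronger than the common independence oracle, while the maximum rank oracle alone is useless when one matroid is free.
They solved the weighted problem with the rank sum oracle, and with the common independence and maximum rank oracles together.
With the common independence oracle alone, they solved the unweighted problem when one matroid is a partition matroid with unit capacities, and the weighted problem when one matroid is an elementary split matroid.
They left the general case open, even without weights.

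Later progress concerned the minimum rank oracle.
Bárász, Bérczi, Király, Oki, Yamaguchi, and Yokoi~\cite{BBKOYY} solved the unweighted problem and several weighted special cases.
Oki~\cite{Oki26} then solved the weighted problem in strongly polynomial time with $\Ord(\kmax^3n^2)$ oracle calls, where $n$ is the size of the ground set and $\kmax$ is the largest size of a common independent set.
That algorithm asks, for every small exchange, whether it contains an edge of both exchangeability graphs, and turns the answers into a linear description of a tangent cone.
The common independence oracle cannot answer these questions.
For example, if every independent set of the second matroid is independent in the first, then it gives the same answers as when the first matroid is free.

\subsection{Our Contributions}

Our main result answers the question of~\cite{BKYY23} for arbitrary matroids and arbitrary weights.

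\begin{theorem}\label{thm:main}
Let two matroids on a ground set $V$ be given only by their common independence oracle, and let $w\in\Q^V$.
A deterministic strongly polynomial-time algorithm computes $\kmax$ and, for every $k\in\{0,\dots,\kmax\}$, a common independent set of size $k$ that has maximum weight among those of size $k$.
\end{theorem}

One call to the rank sum or minimum rank oracle decides common independence.
Hence Theorem~\ref{thm:main} implies the tractability of matroid intersection in all the cases listed above.

The proof reduces the problem to improving a given common independent set $I$.
We maintain a \emph{record} of statements of the form ``these two exchanges do not lie in opposite exchangeability graphs at $I$'' and ``this exchange lies in neither graph.''
There are only polynomially many such statements.
The record defines a linear program that serves as a guess for the tangent cone at $I$.
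We show that this program yields a better set, or a proof that $I$ is optimal, or a way to enlarge the record.
To enlarge the record, we need to solve unweighted problems on smaller minors.
A plain recursion would take exponential time.
Instead, we attempt each smaller problem with the same record, and if an attempt fails, we abandon the current problem and learn from the smaller one.

Several ingredients come from earlier work.
From Oki~\cite{Oki26} we take the tangent cone viewpoint, the idea of conditioning on a single exchange to obtain a tractable family of tight sets, and a device for linearizing a quadratic uncrossing potential.
Uncrossing for matroid intersection goes back to Edmonds~\cite{Edm70}.
The overall scheme is in the spirit of learning from counterexamples~\cite{Ang88} and of the way Impagliazzo and Wigderson~\cite{IW01} combine learning with downward self-reducibility.

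Our second result improves the bound of~\cite{Oki26} in its own model by a factor of $\kmax n$.

\begin{theorem}\label{thm:minrank}
Under the minimum rank oracle, the problem of Theorem~\ref{thm:main} with $w\in\R^V$ can be solved in strongly polynomial time with $\Ord((\kmax+1)^2n)$ oracle calls.
\end{theorem}

This matches the number of independence queries in the classical strongly polynomial algorithms with separate access to the two matroids~\cite{BCG86}; see~\cite[Table~1]{EN26} for the current bounds in that model.
In contrast, the number of calls in Theorem~\ref{thm:main} is a polynomial of high degree, which we have not tried to optimize.
We do not know whether the bound of Theorem~\ref{thm:minrank} can be attained with the common independence oracle.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:tight} studies tight sets and introduces records.
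Section~\ref{sec:algorithm} contains the algorithm and the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:minrank} proves Theorem~\ref{thm:minrank}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
The ground set is $V=\{v_1,\dots,v_n\}$ with $n\ge1$.
We abbreviate $Z\cup\{v\}$ and $Z\setminus\{v\}$ to $Z+v$ and $Z-v$.
The characteristic vector of $Z$ is $\chi_Z$, and $d(Z)\coloneqq\sum_{v\in Z}d_v$ for a vector $d$.
A family of sets is \emph{laminar} if any two of its members are disjoint or nested.

\paragraph{Matroids.}
We follow the terminology of~\cite{Sch03}.
The two matroids are $\bM_1=(V,\cI_1)$ and $\bM_2=(V,\cI_2)$, and they may have loops.
We put $\cI\coloneqq\cI_1\cap\cI_2$.
Until Section~\ref{sec:minrank}, ``the oracle'' means the membership test for $\cI$.

\paragraph{Computational model and linear programming.}
An oracle call counts as one operation.
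A \emph{strongly polynomial} algorithm performs a number of arithmetic operations, comparisons, and oracle calls that is polynomial in $n$, and on rational input it uses space polynomial in the input length.
We use the polynomial-time solvability of rational linear programs, together with the following preprocessing result.

\begin{proposition}[Frank and Tardos~\cite{FT87}]\label{prop:ft}
Given $w\in\Q^V$, one can find in strongly polynomial time a vector $\bar w\in\Z^V$ whose encoding length is polynomial in $n$, such that $w^\top a$ and $\bar w^\top a$ have the same sign for every $a\in\{0,\pm1\}^V$.
\end{proposition}

\section{Tight Sets and Records}\label{sec:tight}

Fix a common independent set $I$ and a symbol $\star\notin V$.
All minors considered below share this $I$, so that facts learned in one minor remain meaningful in the others.

\subsection{Tight Sets and Exchangeability Graphs}

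A \emph{cell} is a pair $(x,y)\in(V\setminus I)\times(I+\star)$.
For $i\in\{1,2\}$, let $E_i$ consist of the cells $(x,\star)$ with $I+x\in\cI_i$ and the cells $(x,y)$ such that $I+x\notin\cI_i$ and $y$ lies in the unique circuit of $\bM_i$ contained in $I+x$.
For $A\subseteq I$ and $x\in V\setminus I$, we then have
\begin{equation}\label{eq:span}
A\text{ spans }x\text{ in }\bM_i\iff y\in A\text{ for every cell }(x,y)\in E_i .
\end{equation}
The sets $E_1$ and $E_2$ are unknown to the algorithm.

Let $K\subseteq I$, which we think of as contracted.
The following notions for subsets of $V\setminus K$ are all relative to $K$; we add the words ``over $K$'' when necessary.
\begin{itemize}
\item A set $J$ is \emph{feasible} if $J\cup K\in\cI$.
\item A set $Z$ is \emph{saturated} if $|J|\le|I\cap Z|$ for every feasible $J\subseteq Z$.
\item The \emph{boundary} of $Z$ is the set of cells $\partial Z\coloneqq(Z\setminus I)\times\bigl((I+\star)\setminus(Z\cup K)\bigr)$.
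\item A set $Z$ is \emph{$i$-tight} if $\partial Z\cap E_i=\emptyset$, and \emph{tight} if it is $1$-tight or $2$-tight.
\end{itemize}
By~\eqref{eq:span}, $Z$ is $i$-tight exactly when $(I\cap Z)\cup K$ spans $Z$ in $\bM_i$.
Hence every tight set is saturated.
The $i$-tight sets are closed under union and intersection, because they are defined by the implications $x\in Z\Rightarrow y\in Z\cup K$ for $(x,y)\in E_i$.
Note that saturation depends only on $\cI$, whereas tightness depends on the two matroids.

Let $D$ be the digraph on $V$ that has, for $x\notin I$ and $y\in I$, an arc $y\to x$ if $(x,y)\in E_1$ and an arc $x\to y$ if $(x,y)\in E_2$.
We call $x\in Z\setminus I$ a \emph{source} of $Z$ if some cell $(x,y)$ lies in $\partial Z\cap E_1$, and a \emph{sink} of $Z$ if some cell $(x,y)$ lies in $\partial Z\cap E_2$.
Thus $Z$ is $1$-tight if and only if it has no source, and $2$-tight if and only if it has no sink.

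Up to arcs that enter sources or leave sinks, the induced subgraph $D[Z]$ is the usual exchange digraph of $I\cap Z$ in the minors $(\bM_1/K)|Z$ and $(\bM_2/K)|Z$.
The augmenting path theorem therefore takes the following form.

\begin{proposition}[{see~\cite[Section~41.2]{Sch03}}]\label{prop:path}
A set $Z\subseteq V\setminus K$ is not saturated if and only if $D[Z]$ contains a directed path, possibly a single vertex, from a source of $Z$ to a sink of $Z$.
\end{proposition}

Saturation reduces to smaller sets at the cost of one oracle call.

\begin{lemma}\label{lem:self}
A set $U\subseteq V\setminus K$ is saturated over $K$ if and only if all of the following hold:
\textup{(i)} $U-x$ is saturated over $K$ for every $x\in U\setminus I$;
\textup{(ii)} $U-y$ is saturated over $K+y$ for every $y\in U\cap I$;
\textup{(iii)} $|U\setminus I|\le|U\cap I|$ or $(U\setminus I)\cup K\notin\cI$.
\end{lemma}

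\begin{proof}
A feasible set $J\subseteq U$ with $|J|>|I\cap U|$ omits some $x\in U\setminus I$, contains some $y\in U\cap I$, or equals $U\setminus I$.
The three conditions exclude exactly these three possibilities.
\end{proof}

\subsection{Partitioning Saturated Sets}

By the matroid intersection theorem, a saturated set is the disjoint union of a $1$-tight set and a $2$-tight set.
Saturation tests suffice to find a partition into tight sets if we allow more parts and do not ask in which matroid each part is tight.

\begin{lemma}\label{lem:partition}
Let $Z\subseteq V\setminus K$ be nonempty and saturated.
In polynomial time, using polynomially many tests of whether a subset of $Z$ is saturated over $K$, we can partition $Z$ into nonempty tight sets.
\end{lemma}

\begin{proof}
It suffices to either partition $Z$ into two nonempty saturated sets or conclude that $Z$ is tight, since we can then repeat on the parts.
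Let $Y\coloneqq Z\cap I$.
For each $t\in Z\setminus I$, start with $A\coloneqq\{t\}$ and repeat the following two steps.
\begin{enumerate}
\item Put $L\coloneqq A\cup\{y\in Y\mid A\cup(Y-y)\text{ is not saturated}\}$.
If $Z\setminus L$ is saturated, stop.
\item By greedy deletion, find an inclusion-minimal $A'\subseteq(Z\setminus I)\setminus A$ such that $A'\cup(Y\setminus L)$ is not saturated.
Add $A'$ to $A$.
\end{enumerate}
Subsets of $I$ are saturated, so $A'\ne\emptyset$ and the process stops within $n$ rounds.
If for some $t$ the final set $L$ is saturated and differs from $Z$, we return the partition $\{L,Z\setminus L\}$.
We claim that otherwise $Z$ is tight.

If $Z$ has no sink, it is $2$-tight.
So consider the run in which $t$ is a sink of $Z$.
We show that the following invariant holds throughout:
\begin{equation}\label{eq:inv}
\text{every element of $A$ can reach a sink of $Z$ in $D[A\cup Y]$.}
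\end{equation}
It holds at the start.
Suppose that it holds at the beginning of a round.
Since $Z$ is saturated, Proposition~\ref{prop:path} shows that $A$ contains no source of $Z$.
Hence, for $y\in Y$, the sources of $A\cup(Y-y)$ are exactly the elements $x\in A$ with $y\to x$.
If there is no such $x$, then $A\cup(Y-y)$ is saturated.
If there is one, follow the path from $x$ given by~\eqref{eq:inv}, stopping just before $y$ if the path visits $y$.
This ends at a sink of $A\cup(Y-y)$, so that set is not saturated.
Therefore $L$ consists of $A$ and the elements of $Y$ that have an arc into $A$.
In particular, $L$ has no source, so it is $1$-tight.

In the second step, $A'\cup(Y\setminus L)$ contains a path from one of its sources to one of its sinks.
By minimality, this path visits all of $A'$.
Its last vertex either is a sink of $Z$ or has an arc to some $y\in Y\cap L$, which in turn has an arc into $A$.
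So~\eqref{eq:inv} is preserved.

The final set $L$ of this run is thus $1$-tight, and hence saturated.
As no partition was returned, $L=Z$.
\end{proof}

\subsection{Records}

A \emph{record} consists of a set $N$ of cells and a set $\cN$ of unordered pairs $\{e,f\}$ of cells, where $e=f$ is allowed.
It is \emph{valid} if
\[
N\cap(E_1\cup E_2)=\emptyset\qquad\text{and}\qquad\{e,f\}\notin\cN\ \text{ for all }e\in E_1,\ f\in E_2 .
\]
The empty record is valid, and every record has $\Ord(n^4)$ entries.

Let $Z\subseteq V\setminus K$.
We call $Z$ \emph{certified} if $\{e,f\}\in\cN$ for all $e,f\in\partial Z$.
An \emph{anchor} of $Z$ is a cell $e\in\partial Z\setminus N$ such that $\{e,f\}\in\cN$ for all $f\in\partial Z$.
We call $Z$ \emph{plausible} if $\partial Z\subseteq N$ or $Z$ has an anchor.
Certified sets give proofs of optimality, while plausible sets are easier to optimize over.

\begin{lemma}\label{lem:record}
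Suppose that the record is valid.
Then every certified set is tight and plausible.
Moreover, each of the following \emph{updates} strictly enlarges the record and keeps it valid.
\begin{itemize}
\item[\textup{(U1)}] Given a tight set $Z$ that is not certified, add all pairs of cells of $\partial Z$ to $\cN$.
\item[\textup{(U2)}] Given a plausible set $Z$ that is not saturated, add an anchor of $Z$ to $N$.
\end{itemize}
\end{lemma}

\begin{proof}
If $Z$ is certified, then $\partial Z$ cannot meet both $E_1$ and $E_2$, so $Z$ is tight.
Also, every cell of $\partial Z\setminus N$ is an anchor, so $Z$ is plausible.
In (U1), $\partial Z$ misses $E_1$ or $E_2$, so the new pairs preserve validity.
In (U2), $Z$ is not tight, so $\partial Z$ meets both $E_1$ and $E_2$.
Thus $\partial Z\not\subseteq N$, and $Z$ has an anchor $e$.
This cell is paired in $\cN$ with a cell of $E_1$ and with a cell of $E_2$, so it belongs to neither set.
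\end{proof}

\section{The Algorithm}\label{sec:algorithm}

The core of Theorem~\ref{thm:main} is the following augmentation step.

\begin{theorem}\label{thm:improve}
Given $I\in\cI$ and $c\in\Z^V$, we can find $J\in\cI$ with $c(J)>c(I)$, or conclude that there is none, in time polynomial in $n$ and the encoding length of $c$.
\end{theorem}

We work with \emph{subproblems} $(U,K,c)$, where $K\subseteq I$, $U\subseteq V\setminus K$, and $c\in\Z^U$.
The task is to find a set $J\subseteq U$ that is feasible over $K$ and satisfies $c(J)>c(I\cap U)$, or to conclude that there is none.
Theorem~\ref{thm:improve} is the subproblem $(V,\emptyset,c)$, and testing whether $Z$ is saturated over $K$ is the subproblem $(Z,K,\chi_Z)$.
Throughout, the record is assumed to be valid.

\subsection{Tie-Breaking and the Linear Program}

Fix a subproblem with $U\ne\emptyset$.
Let $\beta\coloneqq n!+1$, and define $\eta\in\Z^U$ by $\eta_{v_j}\coloneqq\beta^j$ if $v_j\in I$ and $\eta_{v_j}\coloneqq-\beta^j$ otherwise.
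Put $\tilde c\coloneqq\beta^{n+1}c+\eta$.
Every nonzero $a\in\Z^U$ with $\|a\|_\infty\le n!$ satisfies $0<|\eta^\top a|<\beta^{n+1}$, and $\eta(J)\le\eta(I\cap U)$ for all $J\subseteq U$.
It follows that
\begin{alignat}{2}
&\tilde c^\top a\ne0&&(a\in\Z^U,\ 0<\|a\|_\infty\le n!),\label{eq:generic}\\
&\tilde c(J)>\tilde c(I\cap U)\iff c(J)>c(I\cap U)&\qquad&(J\subseteq U).\label{eq:sign}
\end{alignat}

Let $\cP$ be the family of nonempty subsets of $U$ that are plausible over $K$, and let $\sigma\coloneqq\chi_{U\setminus I}-\chi_{U\cap I}$.
Consider the linear program
\begin{equation}\label{eq:primal}
\max\bigl\{\tilde c^\top d\bigm| d\in\R^U,\ d(Z)\le0\ (Z\in\cP),\ d_x\ge0\ (x\in U\setminus I),\ \sigma^\top d\le1\bigr\}
\end{equation}
and its dual
\begin{equation}\label{eq:dual}
\min\Bigl\{\lambda\Bigm|\lambda\sigma+\sum_{Z\in\cP}\pi_Z\chi_Z-\sum_{x\in U\setminus I}\mu_x\chi_{\{x\}}=\tilde c,\ \ \lambda,\pi,\mu\ge0\Bigr\}.
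\end{equation}
For $y\in U\cap I$, the set $\{y\}$ has empty boundary and so belongs to $\cP$.
Hence $\sigma^\top d=\|d\|_1$ on the feasible region of~\eqref{eq:primal}.
This region is bounded and contains $0$, so both programs have optimal solutions.

We select a dual optimum by minimizing the potential
\[
\Phi(\pi)\coloneqq\sum_{Z\in\cP}\varphi(|Z|)\,\pi_Z,\qquad\text{where }\varphi(z)\coloneqq(z-1)(n^2-z).
\]
The function $\varphi$ is nonnegative on $\{1,\dots,n\}$, and it favors both splitting and uncrossing:
\begin{align}
\varphi(a+b)-\varphi(a)-\varphi(b)&=n^2-2ab>0\qquad(a,b\ge1,\ a+b\le n),\label{eq:split}\\
\varphi(|Z|)+\varphi(|Z'|)-\varphi(|Z\cap Z'|)-\varphi(|Z\cup Z'|)&=2\,|Z\setminus Z'|\,|Z'\setminus Z|.\label{eq:uncross}
\end{align}

\begin{lemma}\label{lem:lp}
In polynomial time and without oracle calls, we can compute an optimal solution $(\lambda,\pi,\mu)$ of~\eqref{eq:dual} that minimizes $\Phi$ among all optimal solutions and whose support $\cL\coloneqq\{Z\mid\pi_Z>0\}$ has polynomial size.
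If $\lambda>0$, then~\eqref{eq:primal} has a unique optimal solution $d$, which can be computed in polynomial time.
It satisfies $\sigma^\top d=1$, and the solutions $d'\in\R^U$ of
\begin{equation}\label{eq:slack}
d'(Z)=0\quad(Z\in\cL),\qquad d'_x=0\quad(\mu_x>0)
\end{equation}
are exactly the multiples of $d$.
\end{lemma}

\begin{proof}
For a cell $f=(x,y)$ with $x\in U$ and $y\notin K$, the condition $f\notin\partial Z$ is the implication $x\in Z\Rightarrow y\in Z$.
Hence $\cP$ is the union of the following polynomially many families of subsets of $U$, each defined by such implications and by prescribing some elements to be in or out of $Z$.
\begin{itemize}
\item For each $v\in U$: the sets $Z$ with $v\in Z$ and $f\notin\partial Z$ for all $f\notin N$.
\item For each cell $e=(t,b)\notin N$ with $t\in U$ and $b\notin K$: the sets $Z$ with $t\in Z$, $b\notin Z$, and $f\notin\partial Z$ for all $f$ with $\{e,f\}\notin\cN$.
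\end{itemize}
For one such family, the conic hull of the vectors $(\chi_Z,1)$ consists of the pairs $(q,m)\in\R^U\times\R$ satisfying $0\le q_v\le m$ for all $v\in U$, $q_v=m$ or $q_v=0$ for the prescribed elements, and $q_x\le q_y$ for each implication.
Here $q_y$ means $0$ if $y\notin U$.
Indeed, for such a pair, the level sets $\{v\mid q_v>\theta\}$ with $0\le\theta<m$ belong to the family, and they express $(q,m)$ as a conic combination with at most $n+1$ terms.

To make $\Phi$ linear, we use the device of~\cite[Section~5.2]{Oki26}.
For each family and each $s\in\{1,\dots,n\}$, take one copy $(q,m)$ of the corresponding cone, with cost $(n^2+1-2s)\,q(U)+(s^2-n^2)\,m$.
In this copy, the vector $(\chi_Z,1)$ costs $\varphi(|Z|)+(|Z|-s)^2$, which is at least $\varphi(|Z|)$, with equality for $s=|Z|$.
In~\eqref{eq:dual}, replace $\sum_Z\pi_Z\chi_Z$ by the sum of all the vectors $q$.
This gives a linear program of polynomial size.
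Minimize $\lambda$, then minimize the total cost with $\lambda$ fixed, and decompose each copy into level sets.
The result is the required solution.

The vectors $\sigma$, $\chi_Z$ $(Z\in\cL)$, and $\chi_{\{x\}}$ $(\mu_x>0)$ span $\R^U$.
Otherwise, by Cramer's rule, some nonzero $a\in\Z^U$ with $\|a\|_\infty\le n!$ would be orthogonal to all of them, and hence to $\tilde c$, contrary to~\eqref{eq:generic}.
So the solution space of~\eqref{eq:slack} has dimension at most one.
If $\lambda>0$, complementary slackness shows that every optimal $d$ satisfies~\eqref{eq:slack} and $\sigma^\top d=1$.
These equations determine $d$.
\end{proof}

\subsection{Algorithm Description}

The procedure \Chk{} (Algorithm~\ref{alg:check}) attempts to solve a subproblem from the current record.
It makes at most one oracle call and does not change the record.

\begin{algorithm}[ht]
\caption{$\Chk(U,K,c)$}\label{alg:check}
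\begin{algorithmic}[1]
\Ensure a feasible $J\subseteq U$ with $c(J)>c(I\cap U)$, ``none'', or ``fail''
\If{$U=\emptyset$} \Return ``none'' \EndIf
\State Compute $(\lambda,\pi,\mu)$ and $\cL$ as in Lemma~\ref{lem:lp}
\If{$\lambda=0$ and every member of $\cL$ is certified} \Return ``none'' \EndIf
\If{$\lambda>0$}
  \State Compute $d$, and put $S\coloneqq\{v\in U\mid d_v\ne0\}$ and $J\coloneqq(I\cap U)\mathbin{\triangle}S$
  \If{$c(J)>c(I\cap U)$ and $J\cup K\in\cI$} \Return $J$ \EndIf
\EndIf
\State \Return ``fail''
\end{algorithmic}
\end{algorithm}

After a failure, the procedure \Lrn{} (Algorithm~\ref{alg:learn}) examines a polynomial-size list of sets in search of an update.
It needs to know which subsets of $U$ are saturated over $K$.
We assume for now that these questions are answered correctly, and explain how in the proof of Theorem~\ref{thm:improve}.

\begin{algorithm}[ht]
\caption{$\Lrn(U,K,c)$}\label{alg:learn}
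\begin{algorithmic}[1]
\Require the data $\lambda$, $\cL$, and (if $\lambda>0$) $S$ of a failed call $\Chk(U,K,c)$
\State Let $\cQ$ consist of the sets $Z\cap Z'$ and $Z\cup Z'$ for all $Z,Z'\in\cL$, including $Z=Z'$
\If{$\lambda>0$}
  \State Add to $\cQ$ the sets $(Z\cap(S\cup I))-y$ for all $Z\in\cL\cup\{U\}$ and $y\in I+\star$
\EndIf
\For{each nonempty $Z\in\cQ$}
  \If{$Z$ is saturated}
    \State Partition $Z$ into tight sets by Lemma~\ref{lem:partition}
    \If{some part is not certified} apply (U1) to that part and stop \EndIf
  \ElsIf{$Z\in\cL$} apply (U2) to $Z$ and stop
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

\begin{lemma}\label{lem:check}
If $\Chk(U,K,c)$ does not fail, then its answer is correct.
\end{lemma}

\begin{proof}
A returned set $J$ has been verified directly, and the case $U=\emptyset$ is trivial.
Suppose that $\lambda=0$ and every member of $\cL$ is certified, and hence saturated.
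For a feasible $J\subseteq U$, the vector $d'\coloneqq\chi_J-\chi_{I\cap U}$ satisfies $d'(Z)\le0$ for $Z\in\cL$ and $d'_x\ge0$ for $x\in U\setminus I$.
The equation in~\eqref{eq:dual} gives $\tilde c^\top d'\le0$, so $c(J)\le c(I\cap U)$ by~\eqref{eq:sign}.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{lem:progress}
If $\Chk(U,K,c)$ fails, then $\Lrn(U,K,c)$ performs an update.
\end{lemma}

\begin{proof}
Suppose that it performs none.
Then
\begin{equation}\label{eq:noupdate}
\begin{gathered}
\text{every member of $\cL$ is saturated, and}\\
\text{every saturated member of $\cQ$ is a disjoint union of certified sets.}
\end{gathered}
\end{equation}
We show in four steps that \Chk{} could not have failed.

\medskip\noindent\emph{Step 1: every member of $\cL$ is certified.}
Otherwise, by~\eqref{eq:noupdate}, some $Z\in\cL$ is a disjoint union of at least two nonempty certified sets, all of which belong to $\cP$.
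Set $\pi_Z$ to zero and add its old value to the variable of each part.
The result is still optimal for~\eqref{eq:dual}, and $\Phi$ decreases by~\eqref{eq:split}, a contradiction.

Since \Chk{} failed, we conclude that $\lambda>0$, so $d$, $S$, and $J$ are defined.
Moreover, $\cL=\cL_1\cup\cL_2$, where $\cL_i$ is the family of $i$-tight members of $\cL$.
The families $\cL_1$ and $\cL_2$ appear only in the analysis.

\medskip\noindent\emph{Step 2: each $\cL_i$ is laminar.}
Suppose that $Z,Z'\in\cL_i$ are neither disjoint nor nested.
Then $Z\cap Z'$ and $Z\cup Z'$ are nonempty $i$-tight members of $\cQ$, so both can be partitioned into certified sets by~\eqref{eq:noupdate}.
Subtract $\min\{\pi_Z,\pi_{Z'}\}$ from $\pi_Z$ and $\pi_{Z'}$, and add it to the variable of each part of these two partitions.
The result is still optimal, and $\Phi$ decreases by~\eqref{eq:uncross} and~\eqref{eq:split}, a contradiction.

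\medskip\noindent\emph{Step 3: $d$ is a multiple of $\chi_J-\chi_{I\cap U}$.}
We define a digraph $G$ with a node $o$ and a node $(i,Z)$ for each $i\in\{1,2\}$ and $Z\in\cL_i$.
For $v\in S$, let $\tau_i(v)\coloneqq(i,Z)$ if $Z$ is the smallest member of $\cL_i$ containing $v$, and let $\tau_i(v)\coloneqq o$ if no member of $\cL_i$ contains $v$.
Each $v\in S$ gives one arc of $G$.
It goes from $\tau_1(v)$ to $\tau_2(v)$ if $v\notin I$, and in the opposite direction if $v\in I$.
Loops and parallel arcs are allowed.

Let $d'\in\R^U$ vanish outside $S$.
By laminarity, $d'(Z)=0$ holds for all $Z\in\cL_i$ if and only if $d'(\tau_i^{-1}(i,Z))=0$ holds for all $Z\in\cL_i$.
Also, $\mu_x>0$ implies $x\notin S$.
Hence $d'$ satisfies~\eqref{eq:slack} if and only if the arc values $\sigma_vd'_v$ obey flow conservation at every node other than $o$, in which case they obey it at $o$ as well.
For $d'=d$, all arc values are positive, so $G$ contains a directed cycle.
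The unit flow on this cycle gives a solution of~\eqref{eq:slack}, which must be a multiple of $d$ by Lemma~\ref{lem:lp}.
Therefore the arcs of $G$ form a single directed cycle, and
\[
d=\frac{1}{|S|}\bigl(\chi_J-\chi_{I\cap U}\bigr).
\]
As $\tilde c^\top d=\lambda>0$, we obtain $c(J)>c(I\cap U)$ from~\eqref{eq:sign}.

Since the arcs form a single cycle, each nonempty fiber of $\tau_i$ over a node other than $o$ consists of one element of $S\setminus I$ and one element of $S\cap I$.
The fiber over $o$ contains at most one element of each kind.

\medskip\noindent\emph{Step 4: $J$ is feasible.}
Fix $i\in\{1,2\}$; we show that $J\cup K\in\cI_i$.
Write $S\setminus I=\{x_1,\dots,x_p\}$.
Define $Z_j$ by $\tau_i(x_j)=(i,Z_j)$, or put $Z_j\coloneqq U$ if $\tau_i(x_j)=o$.
Choose the numbering so that $|Z_1|\le\dots\le|Z_p|$ and the element with $\tau_i(x_j)=o$, if there is one, comes last.
Let $y_j$ be the element of $S\cap I$ in the same fiber as $x_j$, or put $y_j\coloneqq\star$ if there is none.
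For all $j$ and $l$, the choice of numbering and laminarity give the following.
\begin{itemize}
\item[(a)] If $l<j$, then $Z_l$ is $i$-tight and $y_j\notin Z_l$.
\item[(b)] If $l\ne j$ and $x_l\in Z_j$, then $l<j$ and $Z_l\subseteq Z_j$.
\end{itemize}

Consider $W_j\coloneqq(Z_j\cap(S\cup I))-y_j$, which is a member of $\cQ$.
The vector $d$ sums to zero on every fiber over a node other than $o$, and $W_j\cap S$ consists of $x_j$ and a union of such fibers.
Thus $d(W_j)=d_{x_j}>0$.
Since $d(Z)\le0$ for all $Z\in\cP$, the set $W_j$ is not a disjoint union of certified sets.
By~\eqref{eq:noupdate}, it is not saturated, so some cell $(x,b_j)$ lies in $\partial W_j\cap E_i$.

We must have $x=x_j$.
Indeed, any other element of $W_j\setminus I$ is some $x_l\in Z_j$, and by (a) and (b), every cell $(x_l,b)\in E_i$ has $b\in(Z_l\cap I)\cup K\subseteq W_j\cup K$.
Next, if $\tau_i(x_j)\ne o$, then $Z_j$ is $i$-tight, which forces $b_j=y_j$.
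If $\tau_i(x_j)=o$, then $b_j=y_j$ or $b_j\notin U\cup K$.
In all cases,
\[
b_j\notin J\cup K\qquad\text{and}\qquad b_j\notin Z_l\cup K\quad(l<j).
\]
By~\eqref{eq:span} and (a), the set $I-b_j$ therefore spans $x_1,\dots,x_{j-1}$ in $\bM_i$, but it does not span $x_j$.
It also includes $(J\cup K)\cap I$.
Consequently, adding $x_1,\dots,x_p$ to $(J\cup K)\cap I$ one at a time preserves independence in $\bM_i$, and $J\cup K\in\cI_i$.

\medskip
Steps 3 and 4 show that \Chk{} would have returned $J$, a contradiction.
\end{proof}

We can now remove the assumption that saturation tests are available.

\begin{proof}[Proof of Theorem~\ref{thm:improve}]
Start with the empty record and call $\Chk(V,\emptyset,c)$.
If it does not fail, we are done by Lemma~\ref{lem:check}.
Otherwise we obtain an update as described below, and then call $\Chk(V,\emptyset,c)$ again.
By Lemma~\ref{lem:record}, the record stays valid and there are $\Ord(n^4)$ updates.
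It remains to obtain each update in polynomial time.

Suppose that $\Chk(U,K,c')$ has just failed; initially this is the call $\Chk(V,\emptyset,c)$.
Run $\Lrn(U,K,c')$ and answer its saturation questions as follows.
For a proper subset $Z$ of $U$, call $\Chk(Z,K,\chi_Z)$.
For $U$ itself, apply Lemma~\ref{lem:self}, using one oracle call and $|U|$ calls to \Chk{} on sets of size $|U|-1$.

If none of these calls fails, then all answers are correct by Lemma~\ref{lem:check}, and the run ends with an update by Lemma~\ref{lem:progress}.
If one of them fails, abandon the run, which has not yet changed the record.
Replace $(U,K,c')$ by the subproblem on which \Chk{} just failed, and begin a new run of \Lrn{}.
We never return to an abandoned run.

Each replacement decreases $|U|$, and \Chk{} does not fail when $U=\emptyset$.
Hence an update is found within $n$ runs.
Each run takes polynomial time by Lemmas~\ref{lem:partition} and~\ref{lem:lp}.
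\end{proof}

The passage from augmentation to optimization is by standard bit scaling; see~\cite{SWZ95}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $\bar w$ by Proposition~\ref{prop:ft}.
The vectors $w$ and $\bar w$ order the subsets of $V$ in the same way.
Let $c\coloneqq\bar w+(1+\|\bar w\|_1)\chi_V$, which is a positive integer vector.
It orders subsets first by size and then by $w$.

Fix $k\in\{0,\dots,n\}$ and truncate both matroids to rank at most $k$.
The common independent sets of the truncations are the members of $\cI$ of size at most $k$, so we have an oracle for them.
A common independent set of the truncations that maximizes $c$ has size $\min\{k,\kmax\}$ and has maximum $w$-weight for that size.
It thus suffices to maximize $c$ for each $k$.

Let $h$ be the least integer with $\|c\|_\infty<2^h$, and let $c^{(j)}\coloneqq\lfloor c/2^j\rfloor$ coordinatewise.
The empty set is optimal for $c^{(h)}=0$.
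Since $c^{(j)}-2c^{(j+1)}\in\{0,1\}^V$, a set that is optimal for $c^{(j+1)}$ is within $n$ of the optimum for $c^{(j)}$.
So at most $n+1$ applications of Theorem~\ref{thm:improve} turn it into an optimal set for $c^{(j)}$.
After $h$ such phases we have an optimal set for $c^{(0)}=c$.

The encoding length of $c$ is polynomial in $n$.
Hence everything after the preprocessing takes a number of bit operations and oracle calls that is polynomial in $n$ alone.
\end{proof}

\section{Fewer Calls to the Minimum Rank Oracle}\label{sec:minrank}

In this section the oracle returns the smaller of the two ranks of a set.
We keep the algorithm of~\cite{Oki26} and change only the way it gathers information.

\subsection{Reduction to Rectangle Tests}

Let $X$ and $Y$ be finite sets and $F_1,F_2\subseteq X\times Y$.
A \emph{rectangle} is a set $X'\times Y'$ with $X'\subseteq X$ and $Y'\subseteq Y$.
It is \emph{small} if $|X'|,|Y'|\le2$, and \emph{mixed} if it meets both $F_1$ and $F_2$.
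A \emph{test} reveals whether a chosen rectangle is mixed.

\begin{proposition}[{Oki~\cite[Sections~3 and~4]{Oki26}}]\label{prop:oki}
The problem of Theorem~\ref{thm:minrank} has a strongly polynomial-time algorithm with stages $k=0,\dots,\kmax$ and the following properties.
Stage $k$ is associated with known sets $X$ and $Y$ of sizes $k+1$ and $n-k$ and with unknown sets $F_1,F_2\subseteq X\times Y$.
Any rectangle can be tested with one call to the minimum rank oracle.
The stage uses the oracle only to find out which small rectangles are mixed.
\end{proposition}

In~\cite{Oki26}, $X$ is a common base of two auxiliary matroids, $Y$ is its complement, and $F_1$ and $F_2$ are the edge sets of the two exchangeability graphs.
The rectangle $X'\times Y'$ is mixed exactly when the auxiliary minimum rank of $(X\setminus X')\cup Y'$ exceeds $|X\setminus X'|$.
There, all small rectangles are tested one by one.

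\subsection{Determining All Small Rectangles}

\begin{lemma}\label{lem:rect}
In polynomial time and with $\Ord(|X|\,|Y|)$ tests, we can determine which small rectangles are mixed.
\end{lemma}

\begin{proof}
By symmetry, assume $1\le|X|\le|Y|$.
We regard $X$ as the set of rows and $Y$ as the set of columns.
A rectangle that is not mixed either meets exactly one $F_i$, in which case it has \emph{color} $i\bmod2\in\F_2$, or meets neither, in which case it is \emph{blank}.

We use the following \emph{sorting routine}.
Its input is a list of $r$ rectangles, called pieces, such that no piece is mixed and every union of pieces is a rectangle.
One test shows whether both colors occur among the pieces.
If they do, delete pieces greedily while the union stays mixed; this leaves two pieces of opposite colors.
Then test every other piece together with each of these two.
This identifies the blank pieces and partitions the others into the two color classes, without revealing which class has which color.
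The routine uses at most $3r+1$ tests.

\medskip\noindent\emph{Single rows and columns.}
Test every entry by itself.
Then apply the sorting routine to the unmixed entries of each row and of each column.
This takes $\Ord(|X||Y|)$ tests and settles every rectangle that lies in a single row or column.
Call a row or column \emph{resolved} if both colors occur among its unmixed entries.
In a resolved row or column, we know the blank entries and the two color classes.

We introduce unknowns over $\F_2$.
Let $z_{ay}=0$ if the entry $(a,y)$ is blank and $z_{ay}=1$ otherwise.
For a resolved column $y$, let $\kappa_y$ be the color of one designated class.
For any other column $y$, let $\kappa_y$ be the only color that occurs in it, or $0$ if none does.
Then a nonblank unmixed rectangle within column $y$ has color $\kappa_y$ plus a known constant.
We will store affine equations in the unknowns $\kappa_y$ and, separately for each column $y$, affine equations in the unknowns $(z_{ay})_{a\in X}$.

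\medskip\noindent\emph{Pairs of rows.}
Process the pairs $\{a,b\}$ of distinct rows one at a time.
Let $W$ be the set of columns $y$ for which the piece $P_y\coloneqq\{a,b\}\times\{y\}$ is not mixed; this set is already known.
Every rectangle $\{a,b\}\times Y'$ with $Y'\not\subseteq W$ is mixed.
Test $\{a,b\}\times W$.
If it is not mixed, the pair is settled.
Otherwise, it suffices to find the blank pieces $P_y$ $(y\in W)$ and the color classes of the others.

For $y\in W$, let $\nu_y=0$ if $P_y$ is blank and $\nu_y=1$ otherwise.
We claim that $\nu_y$ is a known affine function of $z_{ay}$ and $z_{by}$.
If row $a$ is resolved, then $z_{ay}$ is known, and $\nu_y=1$ or $\nu_y=z_{by}$ according as $z_{ay}=1$ or $z_{ay}=0$.
The case that row $b$ is resolved is symmetric.
If neither row is resolved, then each has only one color among its unmixed entries, and these two colors differ because $\{a,b\}\times W$ is mixed.
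An unmixed piece $P_y$ then has at most one nonblank entry, so $\nu_y=z_{ay}+z_{by}$.
This proves the claim.

Let $W_0$ be the set of $y\in W$ for which the stored equations of column $y$ determine $\nu_y$, and let $W_1\coloneqq W\setminus W_0$.
We first partition the nonblank pieces indexed by $W_0$ into color classes, by comparing each of them with a fixed one.
Comparing $P_y$ with $P_{y'}$ amounts to finding $\kappa_y+\kappa_{y'}$.
If the stored equations do not determine this value, we test $P_y\cup P_{y'}$ and store the resulting equation.
Next, choose one piece from each of the at most two classes, and apply the sorting routine to these pieces together with those indexed by $W_1$.
Both colors occur in this list, since $\{a,b\}\times W$ is mixed.
So the routine settles the pair $\{a,b\}$ with $\Ord(|W_1|+1)$ tests.
Finally, for each $y\in W_1$, store the equation that gives the value of $\nu_y$.

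\medskip\noindent\emph{Counting the tests.}
An equation is stored only if its linear part is independent of those stored before it in the same system.
Hence at most $|Y|$ comparisons are tested in total, and each column belongs to $W_1$ for at most $|X|$ pairs of rows.
The pairs of rows therefore take $\Ord(|X|^2+|Y|+|X||Y|)=\Ord(|X||Y|)$ tests.
The remaining work consists of polynomially many Gaussian eliminations over $\F_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minrank}]
Run the algorithm of Proposition~\ref{prop:oki}, using Lemma~\ref{lem:rect} in each stage.
Stage $k$ makes $\Ord((k+1)n)$ oracle calls, for a total of $\Ord((\kmax+1)^2n)$.
The additional computation does not involve $w$ and takes time polynomial in $n$.
\end{proof}

\begin{remark}
The computation of an optimal weight splitting from an optimal set $I^*$ in~\cite[Section~5.2]{Oki26} also uses the oracle only to find the mixed small rectangles, at a single base of size $|I^*|+1$.
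Lemma~\ref{lem:rect} thus lowers its number of oracle calls from $\Ord(|I^*|^2n^2)$ to $\Ord((|I^*|+1)n)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ang88}
D.~Angluin.
Queries and concept learning.
\emph{Machine Learning}, 2:319--342, 1988.

\bibitem{BBKOYY}
M.~Bárász, K.~Bérczi, T.~Király, T.~Oki, Y.~Yamaguchi, and Y.~Yokoi.
Matroid intersection under minimum rank oracle.
arXiv:2407.03229.

\bibitem{BKYY23}
K.~Bérczi, T.~Király, Y.~Yamaguchi, and Y.~Yokoi.
Matroid intersection under restricted oracles.
\emph{SIAM Journal on Discrete Mathematics}, 37(2):1311--1330, 2023.

\bibitem{BCG86}
C.~Brezovec, G.~Cornuéjols, and F.~Glover.
Two algorithms for weighted matroid intersection.
\emph{Mathematical Programming}, 36:39--53, 1986.

\bibitem{Edm70}
J.~Edmonds.
Submodular functions, matroids, and certain polyhedra.
In \emph{Combinatorial Structures and Their Applications}, pages 69--87. Gordon and Breach, 1970.

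\bibitem{Edm79}
J.~Edmonds.
Matroid intersection.
\emph{Annals of Discrete Mathematics}, 4:39--49, 1979.

\bibitem{EN26}
A.~Ene and H.~L. Nguyen.
A faster scaling algorithm for maximum weight matroid intersection.
arXiv:2611.15822, 2026.

\bibitem{Fra81}
A.~Frank.
A weighted matroid intersection algorithm.
\emph{Journal of Algorithms}, 2:328--336, 1981.

\bibitem{FT87}
A.~Frank and É.~Tardos.
An application of simultaneous Diophantine approximation in combinatorial optimization.
\emph{Combinatorica}, 7:49--65, 1987.

\bibitem{IW01}
R.~Impagliazzo and A.~Wigderson.
Randomness vs time: Derandomization under a uniform assumption.
\emph{Journal of Computer and System Sciences}, 63:672--688, 2001.

\bibitem{Law75}
E.~L. Lawler.
Matroid intersection algorithms.
\emph{Mathematical Programming}, 9:31--56, 1975.

\bibitem{Oki26}
T.~Oki.
Weighted matroid intersection under minimum rank oracle.
arXiv:2611.10701, 2026.

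\bibitem{Sch03}
A.~Schrijver.
\emph{Combinatorial Optimization: Polyhedra and Efficiency}.
Springer, 2003.

\bibitem{SWZ95}
A.~S. Schulz, R.~Weismantel, and G.~M. Ziegler.
0/1-integer programming: Optimization and augmentation are equivalent.
In \emph{Algorithms -- ESA '95}, volume 979 of \emph{Lecture Notes in Computer Science}, pages 473--483. Springer, 1995.

\end{thebibliography}

\end{document}
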